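# Profinite geometric iterated monodromy groups of rational maps in arbitrary characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a dichotomy for the profinite geometric iterated monodromy groups of all separable rational maps, with no restriction on the characteristic, on wild ramification, or on the critical orbits. Either the map is dynamically affine and the group is virtually abelian, or the group is regular weakly branch and its Hausdorff dimension exceeds a positive constant depending only on the degree. In the second case, all proper quotients are virtually nilpotent. In both cases, the group is finitely invariably generated as soon as it is topologically finitely generated. For non-Lattès maps over finite fields with no periodic critical point, the group is finitely generated, just infinite and regular branch. We also show that finite generation can fail for wildly ramified postcritically finite maps.

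## 1. Introduction

This article addresses the question of how large the Galois groups of the iterates of a rational map must be. Maps that come from one-dimensional algebraic groups have very small Galois groups. We show that there are no other exceptions and no intermediate behaviour, in any characteristic. For every other separable map of degree $d$, the Galois group of the $n$-th iterate has order at least $2^{d^{n-\ell}}$, where $\ell$ depends only on $d$.

The usual way to study these groups is through wreath recursions for generators of the inertia groups. For wildly ramified maps, inertia groups need not be procyclic, and the whole group need not be finitely generated even if the postcritical set is finite. Our proofs use no generators. They rest on genus inequalities for the subfields of the preimage tower.

### 1.1. Profinite iterated monodromy groups

Let $k$ be an algebraically closed field, and let $f\in k(z)$ be separable of degree $d\ge2$. Write $P$ for the *postcritical set*, the union of the forward orbits of the critical values. The map is *postcritically finite* (PCF) if $P$ is finite. This is automatic if $f$ is defined over a finite field. The map is *tame* if its ramification indices are prime to the characteristic.

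Let $t$ be transcendental over $k$. The sets $V_n=f^{-n}(t)\subset\overline{k(t)}$ are the levels of a $d$-ary rooted tree $T$. Put
$$K_n=k(V_n),\qquad \mathcal K=\bigcup_nK_n,\qquad G_n=\operatorname{Gal}(K_n/k(t)).$$
The *profinite geometric iterated monodromy group* of $f$ is
$$G=G^{geom}(f)=\operatorname{Gal}(\mathcal K/k(t))\subset\operatorname{Aut}(T).$$
Its *Hausdorff dimension* is $\liminf_n\log|G_n|/\log|\operatorname{Aut}(T_n)|$, where $T_n$ is the tree truncated at level $n$.

**Definition 1.1** (see [Si, §6.8]). The map $f$ is *dynamically affine* if $f\circ\pi=\pi\circ\psi$, where

- $A$ is $\mathbb G_m$, $\mathbb G_a$ or an elliptic curve;
- $\psi\colon A\to A$ is an isogeny followed by a translation;
- $\pi$ identifies $A/\Gamma$ with an open subset of $\mathbb P^1$, for a finite group $\Gamma$ of automorphisms of $A$.

These are the power, signed Chebyshev and Lattès maps and, in positive characteristic, the additive and subadditive polynomials.

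Pink described $G$ for quadratic polynomials [Pi1] and for quadratic maps with infinite postcritical set [Pi2], in characteristic other than $2$. Adams and Hyde [AH] treated tame unicritical polynomials. Hlushchanka, Lukina and Wardell [HLW] showed, for a class of PCF cubic polynomials over number fields, that $G$ is regular branch, finitely invariably generated, and determined by the ramification portrait. Large monodromy theorems for compositions of polynomials are proved in [KNR, BKN].

Most recently, Zhu [Z] showed that $G$ is regular branch for tame polynomials whose finite critical points all wander. Juul [J] computed $G$ for tame maps with $G_1=S_d$ that satisfy certain parity conditions. Peng [Pe] showed that, for a complex PCF map, $G$ is branch if all its open subgroups have finite abelianization. The expectation that complex PCF maps of hyperbolic type yield weakly branch groups is recorded in [FM]. For iterated monodromy of additive polynomials, see Tedeschi [T].

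### 1.2. Main results

A group $G\subset\operatorname{Aut}(T)$ is *regular weakly branch* over a subgroup $R\ne1$ if $R\times\dots\times R\subset R$, where the $d$ factors act on the subtrees at the first level. It is *regular branch* if, moreover, $R$ has finite index. We use the labelling of $T$ from Section 2.1.

**Theorem 1.2.** *For every $d\ge2$ there is an integer $\ell=\ell(d)$ with the following property. Let $f$ be a separable rational map of degree $d$ over an algebraically closed field of any characteristic.*

1. *If $f$ is dynamically affine, then $G$ is virtually abelian and $|G_n|\le\max(24,d)\,d^n$.*
2. *Otherwise, $G$ is regular weakly branch over a closed normal subgroup that acts non-trivially on $V_\ell$. In particular,*
$$|G_n|\ge2^{d^{\,n-\ell}}\qquad(n\ge\ell),$$
*and the Hausdorff dimension of $G$ is at least $(d-1)\log2/(d^\ell\log d!)$.*

A subset $S$ of a profinite group *invariably generates* it if no proper closed subgroup contains a conjugate of every element of $S$.

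**Theorem 1.3.** *Let $f$ be a separable rational map of degree at least $2$.*

1. *If $f$ is not dynamically affine, then the quotient of $G$ by any non-trivial closed normal subgroup is virtually nilpotent.*
2. *$G$ is finitely invariably generated if and only if it is topologically finitely generated.*

Tame fundamental groups of curves are topologically finitely generated [SGA1, Exp. XIII]. Hence part (2) answers the geometric half of [HLW, Problem 1.10] affirmatively for all tame PCF maps. The next theorem provides a large class of wild maps to which it also applies.

**Theorem 1.4.** *Suppose that the separable map $f$ has no periodic critical point, and that it is either defined over a finite field, or tame and PCF. Then $G$ is topologically finitely generated. If $f$ is not a Lattès map, then $G$ is also regular branch and just infinite, that is, all its non-trivial closed normal subgroups are open.*

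For wild maps, both hypotheses matter.

**Proposition 1.5.**

1. *In characteristic $2$, the maps $f_c(z)=c(z+1/z)$, $c\in k^*$, are PCF, have no periodic critical point, and share one ramification portrait. For $c\in\overline{\mathbb F}_2^{\,*}$ they give infinitely many non-isomorphic groups $G$. For transcendental $c$, the group $G$ is not topologically finitely generated.*
2. *For $f(z)=1/(z^p-z)$ over $\mathbb F_p$, the group $G$ is not topologically finitely generated.*

Thus the analogues of Problems 1.10 and 1.11 of [HLW] have negative answers for wild maps.

### 1.3. Directions for future work

The constant $\ell(d)$ comes from a compactness argument, and we do not compute it. We also leave the following questions open.

**Problem 1.6.** Which maps over a finite field with a periodic critical point have a topologically finitely generated group $G$?

**Problem 1.7.** Is the Hausdorff dimension of $G$ rational for every separable quadratic map in characteristic $2$?

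### 1.4. Organization of the paper

Section 2 fixes notation and characterizes dynamically affine maps. Section 3 contains the ramification estimates. In Section 4 we prove that, for all other maps, $G$ has open orbits on pairs of distinct rays of $T$. Theorem 1.2 is proved in Section 5, Theorems 1.3 and 1.4 in Section 6, and Proposition 1.5 in Section 7.

## 2. Actions on trees and dynamically affine maps

### 2.1. Self-similarity and sections

For $v\in V_n$ put $|v|=n$. The field $k(v)$ contains the ancestors of $v$ and has degree $d^n$ over $k(t)$. Hence $G$ is transitive on each level and on the space $\partial T$ of rays $\xi=(\xi_n)_{n\ge0}$, $\xi_n\in V_n$. Let $\mu$ be the uniform probability measure on $\partial T$, and let $|\xi\wedge\eta|$ be the level of the last common vertex of two rays.

Groups act on the left. Subgroups are closed, and $[A,B]$ denotes the closed commutator subgroup. We write $H_v$ and $H_\xi$ for stabilizers, and $\operatorname{St}(n)$ for the kernel of $G\to G_n$.

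For a vertex $v$, let $K_{n,v}=k(f^{-n}(v))$ and $\mathcal K_v=\bigcup_nK_{n,v}$. For each $x\in V_1$, choose a $k$-isomorphism $\lambda_x\colon\mathcal K\to\mathcal K_x$ with $\lambda_x(t)=x$; compare the algebraic paths of [AH]. For a word $v=x_1\cdots x_n$ put $\lambda_v=\lambda_{x_1}\circ\dots\circ\lambda_{x_n}$, and identify the word with the vertex $\lambda_v(t)$. The *section* of $g\in G$ at $v$ is $g|_v=\lambda_{gv}^{-1}g\lambda_v\in G$. We write $v*g$ for the automorphism of $T$ that acts as $g$ below $v$ and trivially elsewhere.

For $H\subset G$, put $H|_v=\{h|_v:h\in H_v\}$. If $E$ is the fixed field of $H$, then $\lambda_v$ identifies
$$H|_v\cong\operatorname{Gal}\big(\mathcal K_v/(E(v)\cap\mathcal K_v)\big).\tag{2.1}$$
In particular, $G|_v=G$, $(H|_v)|_w=H|_{vw}$, and $[G:H|_v]\le[G:H]$. If $A$ is normal in $G$, then $A|_v$ is normal and depends only on $n=|v|$. We denote it by $A^{(n)}$.

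Linear disjointness is over $k(t)$ unless stated otherwise.

**Lemma 2.1.** *Let $H\subset G$ be open, with fixed field $X$. If $[G:H|_v]=[G:H]$, then $X\subset\mathcal K_v$, and $X$ is linearly disjoint from $k(v)$. In particular, $H$ is transitive on $V_{|v|}$.*

*Proof.* By (2.1), both inequalities in $[X(v)\cap\mathcal K_v:k(v)]\le[X(v):k(v)]\le[X:k(t)]$ are equalities. ∎

### 2.2. Dynamically affine maps

We use Dickson's theorem [VM]: a finite subgroup of $\mathrm{PGL}_2(k)$ is conjugate into $\{z\mapsto az+b\}$, or is dihedral, or is isomorphic to $A_4$, $S_4$, $A_5$, $\mathrm{PSL}_2(\mathbb F_q)$ or $\mathrm{PGL}_2(\mathbb F_q)$. The link between self-similar subgroups and semiconjugacies, which appears in the next proof, is studied by Adams [A].

**Proposition 2.2.** *The following are equivalent:*

- (a) *$f$ is dynamically affine;*
- (b) *every $K_n$ has genus at most $1$;*
- (c) *$G$ is virtually abelian.*

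*In this case, $|\Gamma|\le\max(24,d)$ and $|G_n|\le|\Gamma|d^n$.*

*Proof.* (a)⇒(b). The map $\psi$ is separable of degree $d$. For $\gamma\in\Gamma$ we have $\pi\psi\gamma=\pi\psi$, so $\psi\gamma=\gamma'\psi$ for a unique $\gamma'\in\Gamma$. If $\gamma'=1$, then $\gamma-1$ has finite image, so $\gamma=1$. Thus $\gamma\mapsto\gamma'$ is an automorphism of $\Gamma$.

Choose $y$ with $\pi\psi^n(y)=t$. Every element of $V_n$ then has the form $\pi(\gamma y+a)$ with $a\in A(k)$. So $K_n$ lies in $k(y)$, which has genus at most $1$ and degree $|\Gamma|d^n$ over $k(t)$.

We have $|\Gamma|\le24$ unless $A=\mathbb G_a$. In that case, comparing the linear and leading coefficients in $\psi\gamma=\gamma'\psi$ gives $\gamma^{d-1}=1$.

(b)⇒(c). If some $K_n$ has genus $1$, then $\mathcal K/K_n$ is unramified and hence abelian. Otherwise, every $G_n$ embeds in $\mathrm{PGL}_2(k)$. For large $n$ it has a long chain of normal subgroups, so it is dihedral or conjugate into the affine group. In these groups, a normal subgroup with non-abelian quotient is abelian. So either $G$ is abelian, or $\operatorname{St}(n)$ is abelian for any $n$ such that $G_n$ is non-abelian.

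(c)⇒(a). The elements with open centralizer form an open normal subgroup $U$. Since $G_v\to G$, $g\mapsto g|_v$, is onto, we have $U|_v\subset U$. Comparing indices gives $U|_v=U$.

The centre $C$ of $U$ is open, so it has an open orbit on $\partial T$. Hence some $C|_v$ is transitive on $\partial T$, and it is central in $U|_v=U$. A transitive abelian group is its own centralizer, so $U$ is abelian.

Let $E=k(Y)$ be the fixed field of $U$, where $Y$ is a smooth projective curve. Let $\pi\colon Y\to\mathbb P^1$ be the corresponding Galois cover, with group $\Gamma$. By Lemma 2.1, for $x\in V_1$ the field $E(x)=\lambda_x(E)$ has degree $d$ over $E$. This defines a separable map $\psi\colon Y\to Y$ of degree $d$ with $\pi\psi=f\pi$, all of whose iterates are abelian Galois covers. As before, for each $\gamma\in\Gamma$ we have $\psi\gamma=\gamma'\psi$ with $\gamma'\in\Gamma$. By Riemann–Hurwitz, $Y$ has genus at most $1$. If the genus is $1$, put $A=Y$.

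Suppose the genus is $0$. For $n\ge3$, the deck group of $\psi^n$ is abelian of order greater than $4$, so it is conjugate to a group of scalings or of translations. The increasing union $S$ of the critical sets of the $\psi^n$ therefore has one or two points. It satisfies $\psi^{-1}(S)=S$ and is $\Gamma$-invariant. Put $A=Y\setminus S$. If $|S|=2$, then $\psi=cz^{\pm d}$. If $|S|=1$, then $\psi$ is a Galois polynomial whose deck group consists of translations, so it is additive up to a constant.

In all cases $\psi$ and $\Gamma$ act on $A$ by affine maps. The map $\gamma\mapsto\gamma'$ preserves the subgroup of translations in $\Gamma$. Dividing $A$ by this subgroup, we may assume that it is trivial.

It remains to find a point of $A$ fixed by $\Gamma$, to serve as the origin. If $\Gamma$ is cyclic, take a fixed point of a generator. Otherwise $A$ is a supersingular elliptic curve in characteristic $p\in\{2,3\}$, and $\Gamma$ has a normal subgroup of order $p$. If $u$ is the linear part of a generator of this subgroup, then $1-u$ has degree $4$ or $3$, respectively, so it is bijective on $A(k)$. The subgroup thus has a unique fixed point, which $\Gamma$ fixes. ∎

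## 3. Ramification in the preimage tower

### 3.1. Ramification forces large orbits

For a finite separable extension $X/k(t)$ and $b\in\mathbb P^1(k)$, let $r_b(X)$ be the degree of the part of the different above $b$, divided by $[X:k(t)]$. Put $r_B=\sum_{b\in B}r_b$ and $r=r_{\mathbb P^1(k)}$. By Riemann–Hurwitz,
$$r(X)=2+\frac{2g_X-2}{[X:k(t)]}.$$
So $X$ has genus at most $1$ exactly when $r(X)\le2$.

We recall Castelnuovo's inequality [St2, Thm. 3.11.3]. If $F=F_1F_2$ are function fields over $k$ and $n_i=[F:F_i]$, then
$$g_F\le n_1g_{F_1}+n_2g_{F_2}+(n_1-1)(n_2-1).$$

**Lemma 3.1.** *Let $L,X,Y$ be finite separable extensions of $k(t)$.*

1. *If $X\subset Y$, then $r_b(X)\le r_b(Y)$.*
2. *If $L\subset X\cap Y$, then $r_b(XY)-r_b(X)\le r_b(Y)-r_b(L)$.*
3. *Let the fixed field of $H\subset G$ be an increasing union of finite extensions $X_i$ of $k(t)$. Suppose that, for some ray $\xi$ and some $n$, we have $r(X_i(\xi_n))-r(X_i)\ge2\varepsilon$ for all large $i$. Then $\mu(H\xi)\ge\varepsilon$.*

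*Proof.* Part (1) follows from transitivity of the different.

For (2), pass to completions and write $\mathcal O_Y=\mathcal O_L[y]$. The minimal polynomial of $y$ over $X$ divides its minimal polynomial over $L$. Evaluating derivatives at $y$ shows that the different of $XY/X$ divides that of $Y/L$. Now take normalized degrees.

For (3), let $v$ be a vertex, $a=[X(v):X]$, and $a'=[X(v):k(v)]=a[X:k(t)]d^{-|v|}$. Castelnuovo's inequality gives
$$2g_{X(v)}-2-a(2g_X-2)\le2(a-1)a'.$$
Hence $r(X(v))-r(X)\le2a\,d^{-|v|}$. Take $v=\xi_j$ with $j\ge n$, and $X=X_i$ with $i$ so large that $a=|H\xi_j|$. This gives $|H\xi_j|\ge\varepsilon d^j$, and we let $j\to\infty$. ∎

### 3.2. A bound for wild ramification

The next lemma says that the entire tower above a deep vertex adds very little ramification over any given point.

**Lemma 3.2.** *We have $r_b(K_n)\le4d$ for all $n$ and $b$. Moreover, if $|v|=n$ and $X\subset\mathcal K_v$ is a finite extension of $k(v)$, then*
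$$r_b(X)\le r_b(k(v))+8d^2(n+1)d^{-n}.$$

*Proof.* We use the upper numbering of ramification groups [Se1, Ch. IV]. For a Galois extension $X/k(t)$ with inertia group $I$ above $b$, Hilbert's different formula reads
$$r_b(X)=\int_{-1}^\infty\Big(1-\frac1{|I^u|}\Big)\,du.$$
Lemma 3.1(2) gives $r_b(K_1)\le2d-2$. So for $u=4d-1$ all the groups $I^u$ of $K_1/k(t)$ are trivial.

Embed $\mathcal K$ in a separable closure of the completion $F$ of $k(t)$ at $b$, and write $\mathcal G$ for absolute Galois groups. Let $w'$ be a child of a vertex $w$, and put $F'=FK_{1,w}$. Then $\operatorname{Gal}(F'/F(w))^u=1$. The Herbrand functions satisfy $\Psi_{F'/F(w)}\ge\Psi_{F'/F(w')}$, since the indices of the lower ramification groups do not increase on passing to a subgroup. Therefore
$$\mathcal G_{F(w)}^u=\mathcal G_{F'}^{\Psi_{F'/F(w)}(u)}\subset\mathcal G_{F'}^{\Psi_{F'/F(w')}(u)}\subset\mathcal G_{F(w')}^u.$$
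By induction, $\mathcal G_F^u$ fixes every vertex. Hence $r_b(K_n)\le u+1=4d$.

There are at most $2d-2$ critical points. A single forward orbit meets $f^{-n}(b)$ in at most one point, unless $b$ is periodic. In that case it meets it in at most $n$ non-periodic points and one periodic point. Thus
$$|P\cap f^{-n}(b)|\le2d(n+1).\tag{3.1}$$
Finally, $r_b(X)-r_b(k(v))$ is $d^{-n}$ times the sum, over $a\in f^{-n}(b)$, of the numbers $r_a$ of the extension $X/k(v)$. Each is at most $4d$, and vanishes unless $a\in P$. ∎

### 3.3. Covers whose pullback has small genus

The following is a variant, valid in all characteristics, of a genus bound of Pakovich for fibre products [Pa, Thm. 3.1].

**Lemma 3.3.** *Suppose that $K_m$ has genus at least $2$, and put $\Delta=2d^m(d^m)!$. Let $X/k(t)$ be finite separable and linearly disjoint from $k(v)$, where $|v|\ge m$. If $r(X(v))\le2+2/\Delta$, then $X$ has genus $0$ and $[X:k(t)]\le\Delta$.*

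*Proof.* We may assume $|v|=m$. All vertices of $V_m$ are conjugate over $X$, so Lemma 3.1 gives
$$r(K_m)\le r(XK_m)\le r(X)+d^m\big(r(X(v))-r(X)\big).$$
Since $r(K_m)\ge2+2/(d^m)!$, it follows that
$$\frac2\Delta\ge r(X(v))-2\ge\frac4\Delta+(1-d^{-m})(r(X)-2).$$
Hence $(2g_X-2)/[X:k(t)]\le-2/\Delta$. ∎

## 4. Orbits on pairs of rays

**Theorem 4.1.** *There is an integer $m=m(d)$ such that every separable map of degree $d$ that is not dynamically affine satisfies the following condition.*

$(\mathrm H_m)$ *If $v,w\in V_m$ have different ancestors in $V_1$, then $k(v,w)$ has genus at least $2$.*

First we record a consequence of Lemma 3.1(3). Suppose that $k(\xi_n,\eta_n)$ has genus at least $2$, and let $s=|\xi\wedge\eta|$. This field has degree at most $d^{2n-s}$ over $k(t)$, so its value of $r$ is at least $2+2d^{s-2n}$. Taking $X_i=k(\xi_i)$, we obtain
$$\mu(G_\xi\eta)\ge d^{s-2n}.\tag{4.1}$$

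Write $\xi\sim\eta$ if $k(\xi_n,\eta_n)$ has genus at most $1$ for every $n$. The proof of the theorem has four steps.

1. The relation $\sim$ is an equivalence relation, and $G_\xi$ acts on the class of $\xi$ through a finite group.
2. The level-$n$ vertices of that class generate an extension of $k(\xi_n)$ of bounded degree.
3. A non-trivial class would give curves of bounded genus with too many automorphisms.
4. A constructibility argument makes $m$ uniform.

*Proof.* By Proposition 2.2, some $K_{m_0}$ has genus at least $2$. Let $\Delta$ be the constant of Lemma 3.3 for $m_0$. The relation $\sim$ is reflexive, symmetric, closed and $G$-invariant. For every word $v$, we have $v\xi\sim v\eta$ if and only if $\xi\sim\eta$. Put $Z(\xi)=\{\eta:\eta\sim\xi\}$.

**Step 1.** Fix $n$ and a finite set $F\subset Z(\xi)$. For $i\ge n$, let $X_i=k(\xi_i,\ \eta_n:\eta\in F)$. We have $r(k(\xi_i))=2-2d^{-i}$ and $r(k(\xi_i,\eta_n))\le2$. By Lemma 3.1(2),
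$$r(X_i)\le2+2|F|d^{-i}.$$
Since $r(X_i)$ is non-decreasing in $i$, every $X_i$ has genus at most $1$.

For large $i$, the degree $[X_i:k(\xi_i)]$ is constant, and equals the size of the $G_\xi$-orbit of the tuple $(\eta_n)_{\eta\in F}$. For such $i$, the field $X_i$ is linearly disjoint from $k(\xi_{i+m_0})$ over $k(\xi_i)$. Lemma 3.3, with $\xi_i$ in place of $t$, bounds this degree by $\Delta$. As $n$ and $F$ are arbitrary, the pointwise stabilizer $H(Z)$ of $Z=Z(\xi)$ satisfies
$$[G_\xi:H(Z)]\le\Delta.\tag{4.2}$$

Together with (4.1), this shows that $\eta\sim\xi$ if and only if $G_\xi\eta$ is finite. If $\xi\sim\eta\sim\zeta$, then $H(Z)\subset G_\eta$ has a finite orbit at $\zeta$, and hence so does $G_\xi$. So $\sim$ is an equivalence relation. It has more than one class, since otherwise $K_{m_0}$ would lie in one of the fields $X_i$.

**Step 2.** Let $\Sigma$ be the set of pairs $(\xi,\zeta)$ such that no ray of $Z(\zeta)$ passes through $\xi_1$. The set of first-level vertices met by $Z(\zeta)$ is constant as $\zeta$ runs over an orbit of $\operatorname{St}(1)$, and these orbits are open. So $\Sigma$ is compact. It consists of inequivalent pairs. Hence there is $n_0$ such that $k(\xi_{n_0},\zeta_{n_0})$ has genus at least $2$ for all $(\xi,\zeta)\in\Sigma$.

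For distinct classes $Z,Z'$ and $\xi\in Z$, put
$$s(\xi,Z')=\max_{\zeta\in Z'}|\xi\wedge\zeta|.$$
If $\xi=v\xi'$ and $\zeta=v\zeta'$, then $s(\xi,Z(\zeta))=|v|$ exactly when $(\xi',\zeta')\in\Sigma$. In particular, $\Sigma$ is non-empty. It is $G$-invariant, so every ray occurs as its first coordinate. Thus, for fixed $\xi$, the number $s(\xi,Z')$ takes every non-negative integer value as $Z'$ varies.

Let $J$ be the subgroup generated by $H(Z)$ and $H(Z')$. Choose an integer $e$ with $d^e\ge\Delta^2d^{2n_0}$. We claim that
$$d^{\,s(\xi,Z')}\le[G:J]\le d^{\,s(\xi,Z')+e}\qquad\text{for every }\xi\in Z.\tag{4.3}$$
Let $\zeta\in Z'$ attain the maximum $s=s(\xi,Z')$. Both generating subgroups fix $\xi_s$, which gives the lower bound. By the choice of $n_0$, inequality (4.1) applies with $n=s+n_0$. With (4.2) it gives
$$\mu(J\zeta)\ge\Delta^{-1}d^{-s-2n_0}.$$
The set $JG_\zeta$ has Haar measure $\mu(J\zeta)$. By (4.2) for $Z'$, it is a union of at most $\Delta$ cosets of $J$. This proves (4.3).

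Now fix $\xi\in Z$ and $n$, and choose $Z'$ with $s(\xi,Z')=n+e$. Since $J$ depends only on the two classes, (4.3) gives $s(\eta,Z')\ge n$ for every $\eta\in Z$. So $J$ fixes the field
$$W_n=k(\eta_n:\eta\in Z).$$
Consequently $[W_n:k(\xi_n)]\le D:=d^{2e}$ for all $n$. By Step 1, $W_n$ has genus at most $1$.

**Step 3.** Suppose that some class has two elements. By transitivity of $G$, every class does. By self-similarity, $Z=Z(\xi)$ then accumulates at $\xi$, so it is infinite.

Let $L_n$ be the Galois closure of $W_{n+Dm_0}/W_n$. It is a compositum of boundedly many fields of genus at most $1$, each of bounded degree over $W_n$. By Castelnuovo's inequality, its genus is bounded independently of $n$.

The $D+1$ numbers $[W_n(\xi_i):k(\xi_i)]$, for $i=n,n+m_0,\dots,n+Dm_0$, are non-increasing and at most $D$. So two consecutive ones agree, say at $i$ and $i+m_0$. All elements of $f^{-m_0}(\xi_i)$ are then conjugate to $\xi_{i+m_0}$ over $W_n$. Thus $L_n\supset K_{m_0,\xi_i}$, and $L_n$ has genus at least $2$.

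The setwise stabilizer of $Z$ in $G$ is transitive on $Z$. It preserves all the fields $W_n$, and hence all the fields $L_n$. Therefore
$$|\operatorname{Aut}(L_n/k)|\ge|\{\eta_n:\eta\in Z\}|\longrightarrow\infty.$$
But in every characteristic, the number of automorphisms of a curve of genus $g\ge2$ is bounded in terms of $g$ [St1]. This contradiction shows that $\sim$ is equality. By compactness of $\{(\xi,\eta):\xi_1\ne\eta_1\}$, the map $f$ satisfies $(\mathrm H_m)$ for some $m$.

**Step 4.** Separable maps of degree $d$ are the geometric points of a scheme of finite type over $\mathbb Z$. Condition $(\mathrm H_m)$ says that each component of the curve $f^m(x)=f^m(y)$ not contained in $f^{m-1}(x)=f^{m-1}(y)$ has geometric genus at least $2$. This condition is constructible. Indeed, the normalized components over a geometric generic point spread out to smooth families, and Noetherian induction applies.

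Being dynamically affine is also constructible, by Chevalley's theorem, because all the data in Definition 1.1 have bounded degree by Proposition 2.2.

The maps that are not dynamically affine and fail $(\mathrm H_m)$ therefore form a decreasing sequence of constructible sets. By Step 3 their intersection is empty. The constructible topology is compact, so one of these sets is empty. ∎

Combining Theorem 4.1 with (4.1) and self-similarity, we obtain
$$\mu(G_\xi\eta)\ge d^{-|\xi\wedge\eta|-2m}\qquad\text{for all }\xi\ne\eta.\tag{4.4}$$

## 5. Branch properties

In this section, $f$ is not dynamically affine. Fix $m=m(d)$ from Theorem 4.1 and the corresponding $\Delta$ from Lemma 3.3. Constants depend only on $d$ unless indicated otherwise. Call a subgroup of $G$ *large* if its index is at most $\Delta$. Sections of large subgroups are large.

### 5.1. From large orbits to large sections

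**Lemma 5.1.** *There is a constant $j$ with the following property. If $|v|=j$, and $X\subset\mathcal K_v$ is finite over $k(t)$ and linearly disjoint from $k(v)$, then $X$ has genus $0$ and $[X:k(t)]\le\Delta$.*

*Proof.* Choose $j\ge m$ with $d^j>2d(j+1)$ and $16d^3j(j+1)d^{-j}\le2/\Delta$. Let $B$ be the set of critical values of $f^j$, so that $|B|\le2dj$.

Let $b\notin B$. By (3.1) there is $a\in f^{-j}(b)\setminus P$. The extension $X(v)/k(t)$ is unramified at all places above $v=a$. By linear disjointness, each place of $X$ above $b$ lies under such a place. Hence $X$, and with it $X(v)$, is unramified outside $B$.

Lemma 3.2 now gives $r(X(v))\le2+2/\Delta$, and Lemma 3.3 applies. ∎

**Lemma 5.2.** *Let $N\trianglelefteq U\subset G$ with $[G:U]\le I$, and let $\mu(N\xi)\ge\varepsilon>0$. Then $N|_{\xi_n}$ is large for all $n\ge n(d,I,\varepsilon)$.*

*Proof.* The sequence $[G:U|_{\xi_i}]$ is non-increasing and drops fewer than $I$ times. The sequence $|N\xi_i|d^{-i}$ is non-increasing and at least $\varepsilon$, and each drop multiplies it by at most $1-1/d$. So both are constant on an interval $[i,i+j]$, with $i$ bounded in terms of $d,I,\varepsilon$.

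Replace $N$ and $U$ by their sections at $\xi_i$, and write $\xi_{i+j}=\xi_iv$. Then $N$ is transitive on $V_j$ and $[G:U|_v]=[G:U]$. It suffices to show that $N|_v$ is large.

Let $X_0\subset E$ be the fixed fields of $U$ and $N$. Then $E/X_0$ is Galois and $E$ is linearly disjoint from $k(v)$, so
$$\operatorname{Gal}(E(v)/X_0(v))\cong\operatorname{Gal}(E/X_0).$$
By Lemma 2.1, the field $E(v)\cap\mathcal K_v$ contains $X_0(v)$. Hence it equals $X(v)$ for some $X_0\subset X\subset E$. Applying Lemma 5.1 to the finite subextensions of $X$ gives $[X:k(t)]\le\Delta$. We conclude by (2.1). ∎

**Lemma 5.3.** *There is a constant $c\ge1$ such that, if $A$ and $B$ are large, then $[A,B]|_v$ is large whenever $|v|\ge c$.*

*Proof.* Let $U$ be the normal core of $A\cap B$. Its index is at most $I=(\Delta^2)!$. Put $N=[U,U]$, and let $\xi$ be any ray.

Since $\mu(U\xi)\ge1/I$, there is $\eta=u\xi\ne\xi$ with $u\in U$ and $d^{|\xi\wedge\eta|}\le I$. For $h\in U_\xi$ we have $h\eta=huh^{-1}u^{-1}\eta\in N\eta$. By (4.4),
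$$\mu(N\eta)\ge\mu(U_\xi\eta)\ge I^{-2}d^{-2m}.$$
As $N$ is normal in $G$, all its orbits have the same measure. Apply Lemma 5.2 to $N\trianglelefteq G$. ∎

For a normal subgroup $A$, define its *depth* $\delta(A)$ to be the least $n$ such that $A^{(n)}$ is large, and $\infty$ if there is none. Enlarging $A$ cannot increase its depth, and
$$\delta(A^{(i)})=\max(\delta(A)-i,0),\qquad\delta([A,B])\le\max(\delta(A),\delta(B))+c.\tag{5.1}$$

### 5.2. Rigid stabilizers

For $v\in V_n$, put
$$R_n=\{g\in G:v*g\in G\}.$$
Since $G$ is level-transitive and $G|_v=G$, this is a normal subgroup that does not depend on $v$. Taking sections shows that $R_{n+1}\subset R_n$.

**Lemma 5.4.** *The depth $\delta(R_1)$ is bounded by a constant.*

*Proof.* Choose $n\ge m$ with $16d^3m(n+1)d^{-n}\le d^{-2m}$. Fix a ray $\xi$, and let $w\in V_n$ not lie below $\xi_1$. Let $w'\in V_m$ be the ancestor of $w$, and let $B$ be the set of critical values of $f^m$.

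The field $k(\xi_m,w')$ is unramified outside $B$, and has genus at least $2$ by $(\mathrm H_m)$. Together with Lemma 3.2, this gives
$$r_B(K_{i,w}(\xi_m))\ge2+2d^{-2m},\qquad r_B(K_{i,w})\le2+d^{-2m}\qquad\text{for all }i.$$
By Lemma 3.1, the orbit of $\xi$ under $\operatorname{Gal}(\mathcal K/\mathcal K_w)$ has measure at least $d^{-2m}/2$. The group
$$N_w=\{g\in\operatorname{St}(n):g|_w=1\}$$
is normal of bounded index in $\operatorname{Gal}(\mathcal K/\mathcal K_w)$, and is normal in $\operatorname{St}(n)$. By Lemma 5.2, $N_w|_{\xi_i}$ is large for a constant $i$.

Let $H,H'$ be normal subgroups of $\operatorname{St}(n)$ with large sections at $\xi_i$. Then
$$(H\cap H')|_{\xi_i}\supset[H|_{\xi_i},H'|_{\xi_i}],$$
so $(H\cap H')|_{\xi_{i+c}}$ is large by Lemma 5.3. Applying this fewer than $d^n$ times, we find that $\bigcap_wN_w$ has a large section along $\xi$ at a bounded level. This intersection is contained in $\xi_1*R_1$. ∎

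Non-trivial rigid stabilizers do not by themselves force positive Hausdorff dimension; see [F]. We need a bound on $\delta(R_n)$ that is independent of $n$.

**Proposition 5.5.** *There is a constant $\delta_0$ such that $\delta(R_n)\le\delta_0$ for all $n$.*

*Proof.* Let $|v|=i$, let $a\in R_n$ fix $v$, and let $b\in R_i$. Then $v*[a|_v,b]=[a,v*b]\in R_n$. Therefore $R_{n+i}\supset[R_n^{(i)},R_i]$, and (5.1) gives
$$\delta(R_{n+i})\le\max\big(\delta(R_n)-i,\ \delta(R_i)\big)+c.$$
With $i=1$ and Lemma 5.4, this bounds $\delta(R_c)$ by a constant. With $i=c$, it becomes
$$\delta(R_{n+c})\le\max\big(\delta(R_n),\ \delta(R_c)+c\big).$$
So $\delta(R_n)\le\delta(R_c)+c$ for all multiples $n$ of $c$. Since the groups $R_n$ decrease, the same bound holds for all $n$. ∎

### 5.3. Proof of Theorem 1.2

Part (1) is contained in Proposition 2.2.

For (2), put $R=\bigcap_nR_n$. If $g\in R$ and $x\in V_1$, then $v*(x*g)=(vx)*g\in G$ for every $v$. Hence $R\times\dots\times R\subset R$.

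By compactness, $R^{(\delta_0)}=\bigcap_nR_n^{(\delta_0)}$. This is a decreasing intersection of large subgroups, so it is large. Put $\ell=\delta_0+\Delta$. If $R\subset\operatorname{St}(\ell)$, then $R^{(\delta_0)}\subset\operatorname{St}(\Delta)$ has index at least $d^\Delta>\Delta$, which is impossible. So $R$ acts non-trivially on $V_\ell$.

Finally, the image of $\prod_{v\in V_{n-\ell}}v*R$ in $G_n$ has order at least $2^{d^{n-\ell}}$. The bound on the dimension follows from $\log|\operatorname{Aut}(T_n)|=\frac{d^n-1}{d-1}\log d!$. ∎

## 6. Normal subgroups and invariable generation

We keep the notation of Section 5. Unless stated otherwise, $f$ is not dynamically affine.

### 6.1. Sections of normal subgroups

The next lemma is related to the mixing properties studied by Fariña-Asategui and Radi [FR].

**Lemma 6.1.** *There is an open normal subgroup $M$ with $M^{(1)}=M$ such that every non-trivial normal subgroup $A$ satisfies $A^{(n)}\supset M$ for large $n$. The group $M$ is level-transitive and contains $R$, and its fixed field has genus $0$.*

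*Proof.* Let $a\in A$ move $\xi$. The orbit $A\xi$ contains $G_\xi a\xi$, which has positive measure by (4.4). So $\delta(A)<\infty$ by Lemma 5.2. By (5.1), any two non-trivial normal subgroups have non-trivial commutator, and hence non-trivial intersection.

The index $[G:A^{(n)}]$ is eventually constant and at most $\Delta$. Choose $A_0\ne1$ for which the eventual value is maximal. For every $A\ne1$ and all large $n$, we then have
$$A^{(n)}\supset(A\cap A_0)^{(n)}=A_0^{(n)}.$$
Taking $A=A_0^{(1)}$ shows that the sequence $A_0^{(n)}$ is eventually constant. Let $M$ be its eventual value.

Lemmas 2.1 and 5.1 give level-transitivity and the statement about the genus. Since $M$ is open, it contains $v*R$ for deep vertices $v$. Hence $R\subset M|_v=M$. ∎

### 6.2. Proof of Theorem 1.3

*Part (1).* We use a commutator argument for subdirect products that also appears in [Pe, §4]. Let $A\ne1$ be normal, let $n=\delta(A)$, and put $A'=A\cap\operatorname{St}(n)$. Each $A'|_v$, $v\in V_n$, is open. So the subgroup
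$$U=\{g\in\operatorname{St}(n):g|_v\in A'|_v\text{ for all }v\in V_n\}$$
is open. For each $v$ we have $U\subset A'N_v$, where $N_v=\{g\in\operatorname{St}(n):g|_v=1\}$. Modulo $A$, a commutator of length $d^n$ in $U$ therefore equals a commutator with one entry from each $N_v$. The latter lies in $\bigcap_vN_v=1$. So $UA/A$ is nilpotent.

*Part (2).* Invariable generation implies generation. Conversely, assume that $G$ is topologically finitely generated.

Only primes at most $d$ divide the order of $G$. A finitely generated virtually nilpotent profinite group involving finitely many primes has open Frattini subgroup. By Jordan's theorem, representatives of the cosets of that subgroup invariably generate it. This settles the dynamically affine case.

In the remaining case we argue by induction on the level, as in [HLW, §5.1], but with a generating set built from $R$. We first treat $M$.

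**Step 1: the generating classes.** Fix distinct $x,y\in V_1$, an element $1\ne b\in R$, and a vertex $u$ with $R|_u\supset M$. Let $B$ be the normal closure of $b$ in $G$, and put $B_1=\prod_{z\in V_1}z*B\subset M$. By part (1), there is a finite set $S\subset M$ whose image invariably generates $M/B_1$. We include $x*b$ in $S$.

For $s\in S$, choose $s'\in R$ fixing $u$ with $s'|_u=s$, and put
$$s''=\prod_{i\ge0}(y^ix)*s'\in R.$$
Then $s''\in\operatorname{St}(1)$, $s''|_y=s''$, and $s''|_x=s'$. Let $\mathcal C$ be the union of the $G$-conjugacy classes of all $s''$ and all $s'|_w$, where $w$ runs over the prefixes of $u$. This is a finite union of $M$-classes in $M$, and it contains $S$. Since $G$ is transitive on $V_1$ and $G|_x=G$, every element of $\mathcal C$ has the form $g|_x$ for some $g\in\mathcal C$ fixing $x$.

**Step 2: the induction.** We prove the following for all $i\ge0$.

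$(*_i)$ If a subgroup $H\subset M$ meets every $M$-class in $\mathcal C$, then $H\operatorname{St}(i)\supset M$.

This is trivial for $i=0$. Assume $(*_i)$, and let $H$ be such a subgroup. Then $HB_1=M$, so $H$ is transitive on $V_1$. Consequently, for each $g\in\mathcal C$, the group $H$ contains a conjugate of $g$ by an element of $M_x$. Since $M|_x=M$, the group $H|_x$ again meets every $M$-class in $\mathcal C$. By $(*_i)$, we have $H|_x\operatorname{St}(i)\supset M$.

By the same observation, the group $\{h:x*h\in H\}$ contains an $M$-conjugate of each $G$-conjugate of $b$. It is normalized by $H|_x$, so it contains $B$ modulo $\operatorname{St}(i)$. Thus $H\operatorname{St}(i+1)$ contains $x*B$. By transitivity it contains $B_1$, and hence $HB_1=M$. This proves $(*_{i+1})$.

Therefore representatives of the $M$-classes in $\mathcal C$ invariably generate $M$.

**Step 3: from $M$ to $G$.** Add representatives of the cosets of $M$ in $G$. If $H\subset G$ contains a conjugate of each chosen element, then $HM=G$ by Jordan's theorem. Conjugating inside $H$, we see that $H\cap M$ meets every $M$-class in $\mathcal C$. So $H\supset M$, and $H=G$. ∎

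### 6.3. Proof of Theorem 1.4

**Step 1: the inertia groups are finite.** This step also applies to dynamically affine maps. No orbit passes twice through the same critical point, so the local degrees of all iterates are at most $d^{2d-2}$. In the tame case, this already shows that the inertia groups are finite.

Suppose that $f$ and its critical points are defined over $\mathbb F_q$. The local extension of $\mathcal K/k(t)$ above $b\in P$ is generated by the extensions given by the germs of $f^n$ at the points $a\in f^{-n}(b)$. Discarding initial unramified steps, we may assume that $a$ is critical. These extensions then come from totally ramified separable extensions of $\mathbb F_q((s))$. Their degrees are bounded, and so are their differents, by Lemma 3.2. There are only finitely many such extensions, by Serre's mass formula [Se2]. So again the inertia groups are finite.

Since $P$ is finite, $\mathcal K/K_n$ is unramified for large $n$. The fundamental group of a smooth projective curve is topologically finitely generated [SGA1, Exp. X]. Hence so is $G$.

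Now assume that $f$ is not Lattès. All other dynamically affine maps have a periodic critical point, so $f$ is not dynamically affine. The fixed field of $M$ has genus $0$, so $M$ is generated by its inertia groups. These are finite and form finitely many conjugacy classes. Therefore $M^{ab}$ is finite.

**Step 2: the subgroup $N=[R,R]$ is open.** By (5.1), $N\ne1$. So $Q=G/N$ is finitely generated and virtually nilpotent, by Theorem 1.3. Suppose that it is infinite. Then, for some prime $q$, the Sylow $q$-subgroup of an open normal nilpotent subgroup of $Q$ is a $q$-adic analytic group with non-zero nilpotent Lie algebra $\mathfrak q$.

Choose $n$ with $N^{(n)}\supset M$. The section map $\operatorname{St}(n)\to Q^{V_n}$ has kernel
$$N_n=\prod_{v\in V_n}v*N\subset N.$$
Let $\mathfrak l\subset\mathfrak q^{V_n}$ be the $q$-adic Lie algebra of its image. The group $G$ acts on $\mathfrak q^{V_n}$ through $Q\wr\operatorname{Sym}(V_n)$ and preserves $\mathfrak l$. The map $\operatorname{St}(n)/N_n\to Q$ has open image, so it induces a $G$-equivariant surjection $\mathfrak l\to\mathfrak q$.

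The ideal $\mathfrak a=\mathfrak l\cap[\mathfrak q,\mathfrak q]^{V_n}$ has smaller derived length than $\mathfrak q$, so it does not map onto $\mathfrak q$. Hence $\mathfrak l/\mathfrak a\subset(\mathfrak q^{ab})^{V_n}$ has a non-zero quotient on which $N$ acts trivially.

An open subgroup of $Q$ acts trivially on $\mathfrak q^{ab}$, so $G$ acts on $(\mathfrak q^{ab})^{V_n}$ through a finite group. By Maschke's theorem, $N$ fixes a non-zero vector there. A non-zero coordinate of that vector is fixed by $N^{(n)}$, and so by $M$.

By Maschke's theorem again, $M$ fixes a non-zero linear form on $\mathfrak q^{ab}$. This form gives a non-zero $M$-invariant continuous homomorphism from an open normal subgroup of $M$ to $\mathbb Q_q$. Composing with the transfer gives a non-zero homomorphism $M\to\mathbb Q_q$. This contradicts the finiteness of $M^{ab}$.

**Step 3: conclusion.** Since $R\supset N$ is open, $G$ is regular branch. Suppose that an element $a$ of a normal subgroup $A$ moves a vertex $v\in V_n$. The double commutators $[[a,g],h]$, with $g,h\in v*R$, show that $A\supset v*N$; this is the standard argument of Grigorchuk [G]. So $A\supset N_n$. The latter group is open, because $\operatorname{St}(n)/N_n$ embeds in the finite group $Q^{V_n}$. ∎

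## 7. Wildly ramified examples

In this section we prove Proposition 1.5. Let $p>0$ be the characteristic, and put $\wp(y)=y^p-y$. We use two observations.

- If $h\in k(z)$ and $h(t)\in\wp(\mathcal K)$, then $h(x)\in\wp(\mathcal K)$ for each $x\in V_1$, by applying $\lambda_x$.
- If $\Lambda\subset k$ is an $\mathbb F_p$-subspace of dimension $n$, and $\Lambda t$ or $\Lambda t^{-1}$ lies in $\wp(\mathcal K)$, then $G$ maps onto $(\mathbb Z/p)^n$, by Artin–Schreier theory.

*Part (1).* The only critical point of $f_c$ is $1$, and its orbit is $1\mapsto0\mapsto\infty\mapsto\infty$ for every $c$. We have $V_1=\{x,1/x\}$ with $x+1/x=t/c$. A direct computation gives
$$\wp\big(c(x+1)/t\big)=c/t.$$
Hence $t=c/x+cx\in\wp(\mathcal K)$. If $at\in\wp(\mathcal K)$ with $a\in k$, then also
$$at/c=ax+a/x\in\wp(\mathcal K).$$
Thus $\mathbb F_2[1/c]\,t\subset\wp(\mathcal K)$, and $G$ needs at least $\dim_{\mathbb F_2}\mathbb F_2[1/c]$ topological generators.

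This number is infinite for transcendental $c$. For algebraic $c$ it is unbounded, while each group is topologically finitely generated by Theorem 1.4. So infinitely many isomorphism types occur.

*Part (2).* Here $V_1=x+\mathbb F_p$ with $\wp(x)=1/t$. Put $\Lambda=\{a\in k:a/t\in\wp(\mathcal K)\}$. If $a\in\Lambda$, then
$$-at=\sum_{i\in\mathbb F_p}\frac a{x+i}\in\wp(\mathcal K),$$
and so $ax\in\wp(\mathcal K)$. On the other hand, for $e\in k$,
$$e^p/t=\wp(ex)-\wp(e)\,x.$$
Therefore $\wp(e)\in\Lambda$ implies $e^p\in\Lambda$. The Frobenius map permutes the kernel of each iterate $\wp^n$ on $k$, so by induction $\Lambda$ contains all these kernels. The $n$-th kernel has dimension $n$ over $\mathbb F_p$. Hence $G$ is not topologically finitely generated. ∎
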